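\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\old}{\theta_{\mathrm{old}}}
\newcommand{\summary}[2]{\par\medskip\noindent\fbox{\parbox{0.97\linewidth}{\textbf{#1 (formal summary).} #2}}\par\medskip}

\title[Non-uniqueness with bounded vorticity]{Non-uniqueness for incompressible inviscid flows with bounded vorticity on polygons and rough domains}
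\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper shows that Yudovich's uniqueness theorem for the planar Euler equations fails on every Lipschitz domain with a straight-sided corner of angle larger than $\pi/2$. On such a domain we construct a force with bounded curl and two different solutions with bounded vorticity, both starting from rest. Together with known results, this settles the question for polygons: the theorem holds on rectangles and non-obtuse triangles, and on no other polygon. For every $\alpha<1/2$ it also fails on some simply connected $C^{1,\alpha}$ domain. The construction needs the external force, and the unforced problem remains open.
\end{abstract}

\maketitle

\section{Introduction}

An ideal incompressible fluid in a bounded domain $\Omega\subset\mathbb R^2$ obeys the Euler equations
\begin{equation}\label{eq:euler}
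\partial_tV+V\cdot\nabla V=F-\nabla p,\qquad \dv V=0,\qquad V\cdot N|_{\partial\Omega}=0 .
\end{equation}
Here $V$ is the velocity, $p$ the pressure, $F$ the external force and $N$ the outer normal. The vorticity $\omega=\curl V$ satisfies $\partial_t\omega+V\cdot\nabla\omega=\curl F$. Yudovich \cite{Y} proved that, if $\partial\Omega$ is smooth and the curls of the initial velocity and of the force are bounded, then there is exactly one solution with bounded vorticity.

Weak solutions exist on far rougher domains \cite{Ta,GVL}. Uniqueness is more delicate. Yudovich's proof rests on the estimate $\|\nabla V\|_{L^r}\le Cr\|\omega\|_{L^\infty}$ for large $r$, which is false at an obtuse corner. Whether uniqueness itself survives has been open, even for a regular pentagon. The positive results restrict either the geometry or the vorticity.

Geometric restrictions confine the theory to corners of angle at most $\pi/2$ \cite{BDT,LMW,DT}, or to boundaries without corners. In the second direction, Agrawal and Nahmod \cite{AN2} proved uniqueness without force on simply connected $C^{1,\alpha}$ domains with $\alpha>1/2$. Results for larger angles require the vorticity to have a sign \cite{La}, to be constant near the boundary \cite{LZ,HZ}, or to satisfy a sign and a support condition \cite{AN1}. In the negative direction, Vishik \cite{Vi}, see also \cite{ABC,CFMS}, constructed non-unique forced solutions in the plane with vorticity in $L^r$, for each $2<r<\infty$. His vorticities are unbounded. We know of no earlier example of non-uniqueness with bounded vorticity in a bounded domain.

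We write the equations in the formulation of Br\"uers, Lehrenfeld and Wardetzky \cite{BLW}. They split the velocity into a streamfunction part and a harmonic part, and they drive both by the single term $\omega JV$, where $J$ is the rotation by a right angle. No derivative of the velocity other than $\omega$ occurs. They use this to admit rough velocities and arbitrary topology. We use it for the difference of two solutions. A flow of constant vorticity acts on the difference by pure transport, however singular its gradient is at the boundary.

The main contribution of this paper is to turn that transport into an instability which carries a perturbation from arbitrarily small scales to a fixed scale in finite time. As a consequence, Yudovich's theorem fails at every corner that is larger than a right angle.

Several ingredients come from elsewhere. Obtaining two forced solutions from one solution of the linearized equation is Golovkin's device \cite{Go}, recently used in \cite{DM}. Recycling transient growth through a weak coupling is a familiar idea in hydrodynamic stability \cite{TTRD}, and it underlies the echoes in \cite{BM}. Non-uniqueness through a transfer from small to large scales appears in \cite{CP} for the Navier--Stokes equations.

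\subsection*{Structure and main contributions}
Section~\ref{sec:overview} describes the results and the mechanism informally. Section~\ref{sec:prelim} fixes the weak formulation and collects standard estimates. The analytical core is Section~\ref{sec:growth}, where we amplify a perturbation and pass it on to the next larger scale (Proposition~\ref{prop:scale}). Section~\ref{sec:nonunique} deduces non-uniqueness under a condition on one steady flow (Theorem~\ref{thm:main}). Section~\ref{sec:examples} verifies this condition for corners and for $C^{1,\alpha}$ domains (Theorems~\ref{thm:corner} and~\ref{thm:holder}) and classifies polygons (Corollary~\ref{cor:polygons}).

\section{Overview of main results}\label{sec:overview}

This section explains the construction without estimates. Throughout, $\Omega\subset\mathbb R^2\simeq\mathbb C$ is a bounded connected Lipschitz domain, possibly with holes.

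\subsection*{Notation and differential operators}
We set $J(v_1,v_2)=(-v_2,v_1)$, $\rot\varphi=-J\nabla\varphi$ and $\curl v=\partial_1v_2-\partial_2v_1$. Then
\begin{equation}\label{eq:identities}
v\cdot\nabla v=(\curl v)Jv+\tfrac12\nabla|v|^2,\qquad Jv\cdot\rot\varphi=-v\cdot\nabla\varphi .
\end{equation}
The $L^2(\Omega)$ product $(\cdot,\cdot)$ is extended bilinearly to complex functions, and $\|\cdot\|_r$ is the $L^r(\Omega)$ norm. Matrices carry the operator norm, so that $\|A^{-1}\|=\|A\|$ if $\det A=1$. A field is called harmonic on an open set if its divergence and curl vanish there.

\subsection{Reduction to a linear problem}
Let $V$ be any background flow, and let $w$, with vorticity $\theta$, solve the linearized equation
\[
\partial_t\theta+V\cdot\nabla\theta+w\cdot\nabla\omega=0 .
\]
Then $V+w$ and $V-w$ solve \eqref{eq:euler} with the same force. We therefore look for a background along which $w$ grows out of zero, while the vorticities and the curl of the force stay bounded.

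\subsection{Amplification}
The background consists of two kinds of moves. A \emph{flight} runs a steady flow $U$ of constant vorticity forwards or backwards for a short time. Near a large corner, it stretches one direction by a large factor $M$. A vorticity wave in this direction keeps its amplitude while its wavelength grows by $M$. Hence its velocity grows by $M$.

The return flight would undo this gain. Before it, we apply a \emph{kick}, which is a weak, rapidly oscillating background of strength $\varepsilon$. The kick copies a fraction of the velocity into the wave that the return flight amplifies. Each round thus gains about $\varepsilon M$. Close to the corner, $M$ is so large that a very short and weak kick suffices.

\subsection{Passage between scales}
At distance $d$ from the corner, a fixed number of rounds gains a prescribed power of $1/d$, in a time that is a positive power of $d$. A last kick gives the perturbation a quadrupole moment. Its harmonic far field then seeds the same process at distance $2d$. The transfer loses only a fixed power of $d$, and the times are summable over dyadic $d$.

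\summary{Non-uniqueness}{Suppose that $\Omega$ has a corner of angle in $(\pi/2,2\pi)\setminus\{\pi\}$. Then there are a force with arbitrarily small bounded curl and two different solutions of \eqref{eq:euler} with bounded vorticity and zero initial velocity. The same holds on certain $C^{1,\alpha}$ domains, for each $\alpha<1/2$. The precise statements are Theorems~\ref{thm:main}, \ref{thm:corner} and~\ref{thm:holder}.}

\section{Preliminaries}\label{sec:prelim}

\subsection{Hodge decomposition and vorticity formulation}
Let $J_{L^2}$ be the space of divergence-free $L^2$ fields with zero normal trace, and let $H_N$ be its subspace of curl-free fields. Let $\cS$ consist of the functions in $H^1(\Omega)$ that vanish on the outer boundary and are constant on the boundary of each hole. We use the following standard facts, see \cite[Ch.~I, \S\S2--3]{GR}.

\begin{theorem}[Hodge decomposition]\label{thm:hodge}
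There are orthogonal decompositions
\[
L^2(\Omega;\mathbb R^2)=\nabla H^1\oplus J_{L^2},\qquad J_{L^2}=\rot\cS=\rot H^1_0\oplus H_N .
\]
The dimension of $H_N$ is the number of holes. Smooth, compactly supported, divergence-free fields are dense in $J_{L^2}$.
\end{theorem}

For $\theta\in L^2$ we define $K\theta\in J_{L^2}$ by
\begin{equation}\label{eq:K}
(K\theta,\rot\varphi)=(\theta,\varphi)\qquad\forall\varphi\in\cS .
\end{equation}
This fixes both the streamfunction part and the harmonic part of $K\theta$. We have $\curl K\theta=\theta$ and $\|K\theta\|_2\le C\|\theta\|_2$.

\begin{definition}[Yudovich solution]\label{def:sol}
Let $F\in L^\infty(0,T;L^2)$. A field $V\in C([0,T];J_{L^2})$ is a \emph{Yudovich solution} with force $F$ if $\omega=\curl V\in L^\infty((0,T)\times\Omega)$ and, in the sense of distributions in time,
\begin{equation}\label{eq:weak}
\partial_t(V,W)=(F-\omega JV,W)\qquad\forall W\in J_{L^2}.
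\end{equation}
\end{definition}

\begin{remark}
The choices $W\in\rot H^1_0$ and $W\in H_N$ give the vorticity equation and the harmonic equation of \cite{BLW}. By \eqref{eq:identities} and density, \eqref{eq:weak} is equivalent to the usual weak form of \eqref{eq:euler}.
\end{remark}

The linearization of \eqref{eq:weak} at $V$, for $w$ with $\theta=\curl w$, reads
\begin{equation}\label{eq:lin}
\partial_t(w,W)=-(\theta JV+\omega Jw,W)\qquad\forall W\in J_{L^2}.
\end{equation}

\begin{lemma}[Two solutions with one force]\label{lem:two}
Let $V,w:[0,T]\to J_{L^2}$ be Lipschitz, have bounded curls and satisfy \eqref{eq:lin}. Then $V+w$ and $V-w$ are Yudovich solutions with the force
\[
F=\partial_tV+\omega JV+\theta Jw,\qquad \curl F=\partial_t\omega+V\cdot\nabla\omega+w\cdot\nabla\theta .
\]
\end{lemma}

\begin{proof}
We have $(\omega\pm\theta)J(V\pm w)=\omega JV+\theta Jw\pm(\theta JV+\omega Jw)$. Moreover, $\curl(\omega JV)=\dv(\omega V)$.
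\end{proof}

A \emph{move} is a background $V=\dot s(t)u$, where $s$ is smooth and monotone, starts at $0$, and is constant near both ends of its time interval. The final value of $s$ is the \emph{strength} of the move. The move is a \emph{kick} if $u=\rot\psi$ with $\psi\in C_c^\infty(\Omega)$. It is a \emph{flight} if $u=U$, where $U\in J_{L^2}$ is a fixed field of constant curl. Such a field is smooth in $\Omega$, and its local flow $\Phi_t$ preserves area.

\begin{lemma}[Linearized equation along a move]\label{lem:moves}
Let $\theta_0\in C_c^\infty(\Omega)$. In the following two cases, $w=K\theta$ solves \eqref{eq:lin}.
\begin{enumerate}[i.)]
\item The move is a flight, the flow of $U$ exists on $\supp\theta_0$ for the times involved, and $\theta=\theta_0\circ\Phi_s^{-1}$.
\item The move is a kick, and $\theta$ is the solution with initial value $\theta_0$ of
\begin{equation}\label{eq:kick}
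\partial_s\theta+u\cdot\nabla\theta+K\theta\cdot\nabla\curl u=0 .
\end{equation}
This solution is smooth and supported in $\supp\theta_0\cup\supp\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:identities} and \eqref{eq:K}, equation \eqref{eq:lin} means $\partial_t(\theta,\varphi)=(\theta V+\omega w,\nabla\varphi)$ for all $\varphi\in\cS$. For a flight, $\omega$ is constant in space and $(w,\nabla\varphi)=0$, so only transport remains. For a kick, $\theta V+\omega w$ has compact support and we integrate by parts. Equation \eqref{eq:kick} is solved by iteration, since by interior regularity its last term is a bounded operator on the $C^k$ functions supported in a fixed compact set.
\end{proof}

In particular, the effect of a move depends on its strength but not on its duration.

\subsection{Key estimates and identities}
If $\dv w=0$ and $\curl w=\theta$, then $-\Delta w=\rot\theta$. The standard interior estimates on a disc $B=B(x,r)\subset\Omega$ therefore give
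\begin{align}
|w(x)|&\le C\big(r^{-1}\|w\|_{L^2(B)}+r\|\theta\|_{L^\infty(B)}\big),\label{eq:int1}\\
r|w(x)|+r^2|\nabla w(x)|&\le C\big(\|w\|_{L^2(B)}+r^3\|\nabla\theta\|_{L^\infty(B)}\big),\label{eq:int2}\\
\|\nabla w\|_{L^2(B(x,r/2))}&\le C\big(\|\theta\|_{L^2(B)}+r^{-1}\|w\|_{L^2(B)}\big).\label{eq:int3}
\end{align}
Further, $\partial_{\bar z}(w_1-iw_2)=-i\theta/2$. Thus $w_1-iw_2$ is holomorphic where $\theta=0$. If $\overline B\subset\Omega$ and $f$ is a polynomial, then
\begin{equation}\label{eq:moment}
\oint_{\partial B}f(z)(w_1-iw_2)\,dz=\int_Bf\theta\,dx .
\end{equation}

We also need the following form of the two-constants theorem, see \cite[\S4.3]{Ra}.

\begin{lemma}[Propagation of smallness]\label{lem:twoconst}
Let $D\subset\mathbb C$ be a bounded domain, $E\subset D$ a compact set and $E'\subset D$ a closed disc. There is $\varsigma\in(0,1)$, invariant under dilations of the configuration, such that every bounded holomorphic function $f$ on $D$ satisfies
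\[
\max_E|f|\le\big(\max_{E'}|f|\big)^{\varsigma}\big(\sup_D|f|\big)^{1-\varsigma}.
\]
\end{lemma}

The last estimate expresses that steady planar flows have no exponential stretching away from stagnation points. Its proof is postponed to Appendix~\ref{app}.

\begin{lemma}[Derivatives of a steady flow]\label{lem:flow}
Let $U$ be smooth and divergence-free. Suppose that $|U|$, $|U|^{-1}$, $|\nabla U|$ and $|\nabla^2U|$ are at most $R$ along the trajectory $\Phi_t(x)$, $|t|\le t_0\le1$. Then $\|D\Phi_t(x)\|+\|D^2\Phi_t(x)\|\le CR^{21}$ for $|t|\le t_0$.
\end{lemma}

\section{Growth for the linearized equation}\label{sec:growth}

\subsection{Precise setting}
We write $d_n=2^{-n}$ and $z_n=(d_n,0)$.

\begin{definition}[Stretching condition]\label{def:S}
The domain $\Omega$ satisfies the \emph{stretching condition} if, after a rigid motion, it contains a sector $\{0<|z|<r_0,\ |\arg z|<\pi/4\}$ and the following holds. There are a field $U\in J_{L^2}$ of constant curl and numbers $q\ge1$, $\gamma\in(0,1)$, $t_0>0$ such that, for all large $n$ and all $x\in B(z_n,d_n/4)$:
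\begin{enumerate}[(S1)]
\item $\Phi_t(x)$ exists in $\Omega$ for $|t|\le t_0$, and $\|D\Phi_t(x)\|+\|D^2\Phi_t(x)\|\le d_n^{-q}$;
\item there is $A$ with $|A|\le d_n^\gamma$ and $\|D\Phi_A(x)\|\ge d_n^{-\gamma}$.
\end{enumerate}
\end{definition}

We assume this condition in Sections~\ref{sec:growth} and~\ref{sec:nonunique}. The constants $c,C>0$ depend only on $\Omega$ and the data in Definition~\ref{def:S}, and $n$ is always large in terms of these. Since $\|D\Phi_t^{-1}\|=\|D\Phi_t\|$, condition (S1) implies
\begin{equation}\label{eq:balls}
\Phi_t(B(x,r))\supset B(\Phi_t(x),d_n^qr)\qquad\text{if }\overline B(x,r)\subset B(z_n,d_n/4),\ |t|\le t_0 .
\end{equation}

\begin{definition}[Level and size]
A function $\theta\in C_c^\infty(\Omega)$ has \emph{level $n$ and size $a>0$} if
\[
\supp\theta\subset\bigcup_{j\ge n}B(z_j,d_j/10),\qquad\|\theta\|_\infty\le a,\qquad\max_{|x-z_n|=d_n/5}|K\theta|\ge d_n^{60q}a .
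\]
\end{definition}

\begin{proposition}[Passage to the next scale]\label{prop:scale}
There are $m\in\mathbb N$ and $b\in(0,\gamma)$ with the following property. Let $n$ be large, let $d=d_n$, and let $\old$ have level $n+1$ and size $a$. Then there are a number $a'\ge a/d$ and a sequence of at most $2m+5$ moves, each of strength at most $d^b$ in absolute value, such that the solution $\theta$ starting from $\old$ satisfies:
\begin{enumerate}[i.)]
\item At the end, $\theta$ has level $n$ and size $a'$.
\item At every moment, $\theta=(\old+\tilde\theta)\circ\Phi_s^{-1}$ for some $|s|\le d^\gamma$, with $s=0$ at the end. Here $\supp\tilde\theta\subset B(z_n,d/10)$ and $\|\tilde\theta\|_\infty+\|\nabla\tilde\theta\|_\infty\le a'$.
\item Every kick obeys $\|u\|_\infty+\|\curl u\|_\infty+\|u\cdot\nabla\curl u\|_\infty\le C$.
\end{enumerate}
\end{proposition}

The rest of this section proves the proposition. The moves will be chosen in dependence on $\old$.

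\subsection{Choice of the site}
We first show that the old perturbation is felt near $z_n$.

\begin{lemma}[Far field]\label{lem:far}
There is $P>0$, depending only on $q$, such that $|K\old(x^*)|\ge d^Pa$ for some $x^*\in\overline B(z_n,d/20)$.
\end{lemma}

\begin{proof}
Take $d_{n+1}=d/2$ as the unit of length and set
\[
D=\{0.7<|z|<3,\ |\arg z|<\pi/6\}\setminus\overline B(1,0.15),\quad E=\partial B(1,0.2),\quad E'=\overline B(2,0.1).
\]
The domain $D$ keeps a distance $cd$ from $\partial\Omega$ and from $\supp\old$. So $K\old$ is harmonic on $D$, and \eqref{eq:int1} bounds it there by $Ca/d$. Its maximum on $E$ is at least $(d/2)^{60q}a$. Lemma~\ref{lem:twoconst} gives the claim with $P=(60q+2)/\varsigma$.
\end{proof}

We can now fix the parameters
\begin{equation}\label{eq:mb}
m=\lceil(P+2)/\gamma\rceil,\qquad b=3^{-m-4}\gamma,\qquad\varepsilon=d^b .
\end{equation}
Let $A$ be given by (S2) at $x^*$ and put $\Phi=\Phi_A$. All flights will have strength $A$ and $-A$ alternately. The fluid thus switches between its initial \emph{position~$0$} and \emph{position~$1$}. In these positions the old perturbation induces the velocities
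\[
v^0=K\old,\qquad v^1=K(\old\circ\Phi^{-1}).
\]
They are harmonic on $B(z_n,d/4)$ and on its image under $\Phi$, respectively.

\begin{lemma}[Site]\label{lem:site}
Let $\rho=d^{2q+2}$. There is a point $c_0\in B(z_n,d/15)$ such that, with $c_1=\Phi(c_0)$, $M=\|D\Phi(c_0)\|$ and $\sigma=\max_i|v^i(c_i)|$,
\[
\tfrac12d^{-\gamma}\le M\le d^{-q},\qquad\sigma\ge d^Pa,\qquad|v^i|\le2\sigma\ \text{ on }B(c_i,\rho)\quad(i=0,1).
\]
\end{lemma}

\begin{proof}
We use a doubling argument, as in \cite{PQS}. Let $g(x)=\max\{|v^0(x)|,|v^1(\Phi(x))|\}$. By \eqref{eq:int1} and \eqref{eq:balls}, $g\le Cd^{-q-1}a$ on $B(z_n,d/8)$. Start at $x^*$. Whenever $g$ exceeds twice its current value at a point within distance $d^{q+2}$, move to that point. Since $g(x^*)\ge d^Pa$, this stops after at most $Cn$ steps, at a point $c_0$ with $|c_0-x^*|\le d^{q+1}$. Then $g\le2\sigma$ on $B(c_0,d^{q+2})$, and \eqref{eq:balls} gives the bounds on $v^i$. Finally, (S1) yields $\|D\Phi(c_0)-D\Phi(x^*)\|\le d$.
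\end{proof}

By the singular value decomposition, there are positively oriented Cartesian coordinates $y$ centred at $c_0$, and others centred at $c_1$, in which
\[
D\Phi(c_0)=L,\qquad Ly=(-y_2/M,\,My_1).
\]
Note that $L^{-1}=-L$. In position $i$ we always use the coordinates centred at $c_i$ and write $v=v^i$. We denote by $\Gamma$ the map $\Phi$ or $\Phi^{-1}$ that leads to the other position. By (S1), $\|D^2\Gamma\|\le d^{-4q}$ on $B(0,\rho)$, so that
\begin{equation}\label{eq:affine}
|\Gamma(y)\mp Ly|\le d^{-4q}|y|^2,\qquad\|D\Gamma(y)\mp L\|\le d^{-4q}|y|\qquad(|y|<\rho).
\end{equation}
We set
\begin{equation}\label{eq:param}
\delta=d^{8q},\qquad\mu=\frac M\delta,\qquad h=\frac1{M\mu}\ge d^{10q},\qquad\nu=\sqrt M\,\delta\ge h,
\end{equation}
and $Q=(-\delta,\delta)\times(-M\delta,M\delta)$. Then $|Q|=4\nu^2$, $LQ=Q$, $4Q\subset B(0,6M\delta)$ and $12M\delta\le\rho/2$. By \eqref{eq:affine},
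\begin{equation}\label{eq:Gamma}
\|D\Gamma\|\le2M\ \text{ on }B(0,12M\delta),\qquad\Gamma(Q)\subset2Q,\qquad\Gamma(3Q)\subset4Q .
\end{equation}
Since $v$ is harmonic on $B(0,\rho)$, we also have $|\nabla v|\le C\sigma/\rho$ on $4Q$.

\subsection{Kicks and flights}
All kicks will be \emph{standard}. This means that their strength is at most $1$ in absolute value and that, for $\lambda=\mu$ or $\lambda=M\mu$,
\begin{equation}\label{eq:standard}
\supp\psi\subset3Q,\qquad|D^j\psi|\le C\lambda^{j-2}\quad(0\le j\le4).
\end{equation}
This implies item iii.) of Proposition~\ref{prop:scale}. During a kick we write $\omega=\curl u$.

Standard kicks do not move the old vorticity. In either position we may therefore write $\theta$ as the transported old vorticity plus a new part $\theta'$, and accordingly $w=v+w'$ with $w'=K\theta'$. Initially $\theta'=0$. A flight replaces $\theta'$ by $\theta'\circ\Gamma^{-1}$, and during a kick
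\begin{equation}\label{eq:new}
\partial_s\theta'+u\cdot\nabla\theta'+w\cdot\nabla\omega=0 .
\end{equation}
Hence $\theta'$ has zero mean. Its support stays in the union of the rectangle $3Q$ of the current position and the image of the rectangle $3Q$ of the other position. By \eqref{eq:Gamma} it lies in $4Q$. We measure the perturbation by
\[
\cN=\|w'\|_2+h^3\|\nabla\theta'\|_\infty+\nu\sigma ,
\]
and note that $\|w\|_{L^2(4Q)}\le C\cN$.

\begin{lemma}[Upper bounds]\label{lem:upper}
During a standard kick, $\cN$ grows at most by a factor $C$. A flight multiplies $\cN$ by at most $CM$.
\end{lemma}

\begin{proof}
Consider a kick. Testing \eqref{eq:lin} with $w'$ and using \eqref{eq:identities}, we find
\[
\tfrac12\partial_s\|w'\|_2^2=-(\theta'Ju+\omega Jv,w')=-(w'\cdot\nabla u,w')-(\omega Jv,w').
\]
The right-hand side is at most $C\cN\|w'\|_2$ in absolute value. Next, \eqref{eq:int2} with $r=h$ and the bounds on $v$ give $h|w|+h^2|\nabla w|\le C\cN$ on $3Q$. Since $\lambda\le1/h$, this implies $|\nabla(w\cdot\nabla\omega)|\le Ch^{-3}\cN$. We differentiate \eqref{eq:new}, use $|\nabla u|\le C$ and apply Gronwall's lemma.

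For a flight, the bound on $\nabla\theta'$ follows from \eqref{eq:Gamma}. Let $\zeta$ be a cutoff function for $B(0,6M\delta)$ in $B^*=B(0,12M\delta)$. For $\varphi\in\cS$, let $\bar\varphi$ be the mean of $\varphi\circ\Gamma$ over $B^*$. As $\theta'$ has zero mean, \eqref{eq:K} and Poincar\'e's inequality give
\begin{align*}
(\theta'\circ\Gamma^{-1},\varphi)&=\big(w',\rot[\zeta(\varphi\circ\Gamma-\bar\varphi)]\big)\\
&\le C\|w'\|_2\|\nabla(\varphi\circ\Gamma)\|_{L^2(B^*)}\le CM\|w'\|_2\|\nabla\varphi\|_2 .
\end{align*}
Thus $\|K(\theta'\circ\Gamma^{-1})\|_2\le CM\|w'\|_2$.
\end{proof}

For lower bounds we test against wave packets. Fix an even function $0\le\chi_0\in C_c^\infty(-1,1)$, not identically zero, and let
\[
\chi(y)=\chi_0(y_1/\delta)\,\chi_0(y_2/(M\delta)).
\]
Then $\chi\circ(\pm L)=\chi$ and $|D^j\chi|\le C\delta^{-j}=C(\mu/M)^j$. For a unit vector $e$, a vector $k'$, and a vector $k$ with $|k|\ge\mu$, put
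\[
\Lambda(e,k')=\int\chi\,e^{ik'\cdot y}\,w\cdot e\,dy,\qquad\varphi_k=|k|^{-1}\chi\,e^{-ik\cdot y},\qquad\ell(k)=(\theta',\varphi_k).
\]
The moduli $|\Lambda|$ and $|\ell|$ are even in each argument. With $\hat k=k/|k|$ we have $\ell(k)=(w,\rot\varphi_k)$ and $\rot\varphi_k=iJ\hat k\,\chi e^{-ik\cdot y}+O(1/M)$. Therefore
\begin{equation}\label{eq:ellLambda}
|\Lambda(e_1,\mu e_2)|\ge|\ell(\mu e_2)|-C\nu\cN/M .
\end{equation}

\begin{lemma}[Effect of a kick]\label{lem:kick}
Suppose that $\cN\le B$ and $M^{-1/4}\le\kappa\le\varepsilon$.
\begin{enumerate}[i.)]
\item Let $|k|\in\{\mu,M\mu\}$, $|k'|\le|k|/M$ and $|\Lambda(\hat k,k')|\ge\kappa\nu B$. Then a suitable standard kick achieves $|\ell(k)|\ge c\kappa^2\nu B$.
\item Let $|\Lambda(e_1,\mu e_2)|\ge\kappa\nu B$. Then a suitable standard kick achieves $\mu|(\theta',y_1y_2)|\ge c\kappa^2\nu B$.
\end{enumerate}
In both cases the strength of the kick is at most $\kappa$ in absolute value.
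\end{lemma}

\begin{proof}
Let $G(s)$ be the value of $\ell(k)$, respectively of $\mu(\theta',y_1y_2)$, after a kick of strength $s$ with streamfunction $\psi$. Put $\lambda=|k|$ in case i.) and $\lambda=\mu$ in case ii.).

\emph{First derivative.} We claim that $G'(s)=(w(s),Z_\psi)$ for a field $Z_\psi$ that is linear in $\psi$. In case i.), \eqref{eq:new} and \eqref{eq:K} give this with
\[
Z_\psi=\omega\nabla\varphi_k+\rot(u\cdot\nabla\varphi_k).
\]
Let $\tilde\chi$ be a cutoff function for $2Q$ in $3Q$, and consider the complex function $\psi_*=\lambda^{-2}\tilde\chi\,e^{i(k+k')\cdot y}$. On $Q$, the corresponding quantities are
\begin{align*}
\omega\nabla\varphi_k&=\lambda^{-2}|k+k'|^2\big(-i\hat k\chi+\lambda^{-1}\nabla\chi\big)e^{ik'\cdot y},\\
u\cdot\nabla\varphi_k&=-i\lambda^{-2}J(k+k')\cdot\big(-i\hat k\chi+\lambda^{-1}\nabla\chi\big)e^{ik'\cdot y}.
\end{align*}
The gradient of the second expression is at most $C\lambda^{-1}(|k'|+\delta^{-1})\le C/M$. Hence $Z_{\psi_*}=-i\hat k\,\chi e^{ik'\cdot y}+O(1/M)$.

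In case ii.), let $X=\rot(y_1y_2)=(y_1,-y_2)$. Polarizing \eqref{eq:identities} and integrating by parts, we obtain
\[
\partial_s(\theta',y_1y_2)=-(\theta'Ju+\omega Jw,X)=-(u\cdot\nabla w+w\cdot\nabla u,X)=2\int(u_1w_1-u_2w_2)\,dy .
\]
So $Z_\psi=2\mu(u_1,-u_2)$. For $\psi_*=\mu^{-2}\chi e^{i\mu y_2}$ this gives $Z_{\psi_*}=2ie_1\chi e^{i\mu y_2}+O(1/M)$.

In both cases $Z_{\psi_*}$ is supported in $Q$, and therefore
\[
|(w(0),Z_{\psi_*})|\ge(\kappa-C/M)\nu B\ge\tfrac12\kappa\nu B .
\]
For one of the choices $\psi=\operatorname{Re}\psi_*$ and $\psi=\operatorname{Im}\psi_*$ we thus have $|G'(0)|\ge\frac14\kappa\nu B$. We fix this $\psi$. It satisfies \eqref{eq:standard}. The field $Z=Z_\psi$ is supported in $Q$ and obeys $|Z|+\lambda^{-1}|\nabla Z|\le C$.

\emph{Second derivative.} Let $Y$ be the orthogonal projection of $Z$ onto $J_{L^2}$. Then $\|Y\|_2\le C\nu$ and $\curl Y=\curl Z$. From \eqref{eq:int3} with $r=\rho\ge1/\lambda$ we get $\|\nabla Y\|_{L^2(3Q)}\le C\lambda\nu$. By \eqref{eq:lin} and \eqref{eq:K},
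\[
G''=(\partial_sw',Y)=-\big(w',\rot(Ju\cdot Y)\big)-(\omega Jw,Y).
\]
Since $\lambda|u|+|\nabla u|\le C$, Lemma~\ref{lem:upper} yields $|G''(s)|\le C\nu B$ for $|s|\le1$.

\emph{Conclusion.} For $0<s\le1$, Taylor's formula gives
\[
|G(s)|+|G(-s)|\ge\big(\tfrac12\kappa s-Cs^2\big)\nu B .
\]
We take $s=c\kappa$ and choose the sign of the strength accordingly.
\end{proof}

\begin{lemma}[Effect of a flight]\label{lem:flight}
Let a superscript $+$ denote values after a flight. Then
\[
|\Lambda^+(e_1,\mu e_2)|\ge M|\ell(M\mu e_1)|-C\nu\cN .
\]
\end{lemma}

\begin{proof}
Write $\varphi=\varphi_{\mu e_2}$. We have $\ell^+(\mu e_2)=(\theta',\varphi\circ\Gamma)$ and
\[
\varphi\circ(\pm L)=M\varphi_{\pm M\mu e_1}.
\]
The difference $E=\varphi\circ\Gamma-\varphi\circ(\pm L)$ is supported in $2Q$. Using $|\nabla\varphi|\le C$, $|\nabla^2\varphi|\le C\mu$, \eqref{eq:affine} and \eqref{eq:param}, we find
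\[
|\nabla E|\le Cd^{-4q}\big(M\delta+M\mu\,M^2\delta^2\big)\le Cd^{-4q}M^4\delta\le C .
\]
Hence $|(\theta',E)|=|(w',\rot E)|\le C\nu\cN$. It remains to apply \eqref{eq:ellLambda} after the flight, where $\cN^+\le CM\cN$.
\end{proof}

\subsection{Amplification across one scale}

\begin{proof}[Proof of Proposition~\ref{prop:scale}]
Let $C_1\ge1$ be the product of the two constants in Lemma~\ref{lem:upper}. For $0\le j\le m+1$ set
\[
B_j=C_1(C_1M)^j\nu\sigma,\qquad\kappa_j=\varepsilon^{3^{j+1}}.
\]
By \eqref{eq:mb}, $\varepsilon\ge\kappa_j\ge d^{\gamma/9}\ge M^{-1/4}$. We say that \emph{stage $j$} is reached if
\[
\cN\le B_j\qquad\text{and}\qquad|\Lambda(e_1,k')|\ge\kappa_j\nu B_j
\]
with $k'=\mu e_2$. For $j=0$ we also allow $k'=0$.

\begin{enumerate}[1.)]
\item \emph{Reaching stage $0$.} By at most one flight we go to a position in which $|v(0)|=\sigma$. So far $\theta'=0$ and $\cN=\nu\sigma$. On $Q$ we have $|v-v(0)|\le C\sigma M\delta/\rho\le\sigma/10$. Hence
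\[
|\Lambda(e,0)|\ge c\nu^2\sigma\ge\varepsilon\nu\cN\qquad\text{for }e=e_1\text{ or }e=e_2 .
\]
If $e=e_1$, stage $0$ is reached. If $e=e_2$, we apply Lemma~\ref{lem:kick} i.) with $k=\mu e_2$, $k'=0$ and $\kappa=\varepsilon$. Afterwards $\cN\le B_0$, and \eqref{eq:ellLambda} gives
\[
|\Lambda(e_1,\mu e_2)|\ge(c\varepsilon^2-C/M)\nu^2\sigma\ge\kappa_0\nu B_0 .
\]

\item \emph{From stage $j$ to stage $j+1$.} We apply Lemma~\ref{lem:kick} i.) with $k=M\mu e_1$ and $\kappa=\kappa_j$, and then perform a flight. Afterwards $\cN\le B_{j+1}$ by Lemma~\ref{lem:upper}. Lemma~\ref{lem:flight} gives
\[
|\Lambda(e_1,\mu e_2)|\ge(cM\kappa_j^2-C)\nu B_j\ge\kappa_j^3\,\nu\,C_1MB_j=\kappa_{j+1}\nu B_{j+1},
\]
because $M\kappa_j^2\ge M^{1/2}$ is large and $\kappa_j$ is small.

\item \emph{The last kick.} We stop at the stage $j\in\{m,m+1\}$ at which the fluid is in position $0$. There we apply Lemma~\ref{lem:kick} ii.). This yields
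\begin{equation}\label{eq:quad}
|(\theta',y_1y_2)|\ge c\kappa_j^2\,\nu\mu^{-1}B_j\ge c\,h\nu B_j\ge c\,h^2B_j .
\end{equation}
Altogether we have used at most $2m+5$ moves. Their strengths are bounded by $\varepsilon$, since $|A|\le d^\gamma\le\varepsilon$.

\item \emph{Verification.} Let $a'=h^{-4}B_j$. By Lemma~\ref{lem:site} and \eqref{eq:mb},
\[
a'\ge M^m\sigma\ge2^{-m}d^{P-\gamma m}a\ge a/d .
\]
The function $\tilde\theta$ in ii.) is $\theta'$ in position $0$ and $\theta'\circ\Phi$ in position $1$, and it does not change during flights. It is supported in $B(c_0,6M\delta)\subset B(z_n,d/10)$. Its gradient is bounded by $CMh^{-3}B_j\le a'/2$. This proves ii.). Since the old and the new vorticity have disjoint supports, it also gives $\|\theta\|_\infty\le a'$.

Finally, we use \eqref{eq:moment} on the disc $B(z_n,d/5)$, with $f=(y_1+iy_2)^2$. There $\theta=\theta'$. By \eqref{eq:quad} and \eqref{eq:param},
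\[
\max_{|x-z_n|=d/5}|w|\ge c\,d^{-3}h^6a'\ge d^{60q}a' .
\]
This proves i.).\qedhere
\end{enumerate}
\end{proof}

\section{Non-uniqueness of Yudovich solutions}\label{sec:nonunique}

We now run Proposition~\ref{prop:scale} through all scales.

\begin{theorem}[Non-uniqueness]\label{thm:main}
Let $\Omega$ be a bounded Lipschitz domain that satisfies the stretching condition, and let $T,\eta>0$. Then there are a force $F$ and two Yudovich solutions $V^+,V^-$ on $[0,T]$ with this force such that
\[
V^+(0)=V^-(0)=0,\qquad V^+(T)\ne V^-(T).
\]
Moreover, $F\in L^\infty(0,T;W^{1,r}(\Omega))$ for every $r<\infty$, and $|\curl F|\le\eta$ and $|\curl V^\pm|\le\eta$ almost everywhere in $(0,T)\times\Omega$.
\end{theorem}

\begin{remark}
The force is H\"older continuous in space up to the boundary, so it does not share the singularity of $U$. It is needed to start and stop the moves, and to balance the term $\theta Jw$ in Lemma~\ref{lem:two}. We do not know whether the theorem holds with $F=0$.
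\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\tau_n=d_n^{b/3}$. We fix a large $n_*$ with $(2m+5)\sum_{n\ge n_*}\tau_n\le T$, and a small $a_*>0$. Define $t_{n_*}=T$ and $t_{n+1}=t_n-(2m+5)\tau_n$.

\begin{enumerate}[1.)]
\item \emph{Finitely many scales.} Let $N>n_*$. Fix $0\le\zeta\in C_c^\infty(B(0,1/10))$, not identically zero, with $\|\zeta\|_\infty+\|\nabla\zeta\|_\infty\le1$. The function $d_{N+1}\zeta((x-z_{N+1})/d_{N+1})$ has level $N+1$ and size $1$, by \eqref{eq:moment} with $f=1$. We take it as the value of $\theta$ on $[0,t_{N+1}]$, where the background is zero.

For $n=N,N-1,\dots,n_*$ we apply Proposition~\ref{prop:scale} on the interval $[t_{n+1},t_n]$. Each move is given the duration $\tau_n$, and the background is zero in the remaining time. As the strengths are at most $\tau_n^3$, we can arrange $|\dot s|+|\ddot s|\le C\tau_n$.

This defines a background $V_N$ and a solution $w_N=K\theta_N$ of \eqref{eq:lin} on $[0,T]$. Since \eqref{eq:lin} is linear, we may multiply $w_N$ by a constant so that the final size equals $a_*$. The size $a_j$ at level $j$ then satisfies
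\begin{equation}\label{eq:sizes}
a_j\le a_*\prod_{i=n_*}^{j-1}d_i\qquad(n_*\le j\le N+1).
\end{equation}
In particular, $\|\theta_N\|_\infty\le a_*$ at all times, and $\|w_N(0)\|_2\le Ca_{N+1}\to0$ as $N\to\infty$. On the other hand, $\theta_N(T)$ has level $n_*$ and size $a_*$, and it vanishes near the circle $|x-z_{n_*}|=d_{n_*}/5$. So \eqref{eq:int1} gives
\begin{equation}\label{eq:final}
\|w_N(T)\|_2\ge c\,d_{n_*}^{60q+1}a_* .
\end{equation}

\item \emph{Bounds on the force.} At any time, $\theta_N$ is supported in the union of the disjoint sets $\Phi_s(B(z_j,d_j/10))$, $j\ge n_*$, for some $|s|\le t_0$. On the $j$-th set, $|\nabla\theta_N|\le d_j^{-q}a_j$ by (S1) and Proposition~\ref{prop:scale} ii.). On the same set, $|w_N|\le Cd_j^{-q-1}a_*$ by \eqref{eq:int1} and \eqref{eq:balls}. With \eqref{eq:sizes} we obtain
\[
\|w_N\cdot\nabla\theta_N\|_\infty\le C_*a_*^2,\qquad C_*=C\sup_{j\ge n_*}d_j^{-2q-1}\prod_{i=n_*}^{j-1}d_i<\infty .
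\]
By Lemma~\ref{lem:two}, the fields $V_N^\pm=V_N\pm w_N$ are Yudovich solutions with a common force $F_N$. We use Proposition~\ref{prop:scale} iii.) for kicks, and the constancy of $\curl U$ for flights. This gives, at all times,
\begin{align*}
\|V_N^\pm\|_2+\|\curl V_N^\pm\|_\infty&\le C\tau_{n_*}+Ca_*,\\
\|F_N\|_2+\|\curl F_N\|_\infty&\le C\tau_{n_*}+(C+C_*)a_*^2 .
\end{align*}
Choosing first $n_*$ large and then $a_*$ small, we make both bounds smaller than $\eta$.

\item \emph{Passage to the limit.} By \eqref{eq:weak}, the maps $V_N^\pm:[0,T]\to L^2$ are uniformly Lipschitz. Their values lie in a compact subset of $L^2$. Indeed, in Theorem~\ref{thm:hodge} the harmonic part ranges over a bounded finite-dimensional set. The streamfunction solves the Dirichlet problem for $-\Delta$ with right-hand side $\curl V_N^\pm$, and $L^2$ embeds compactly into $H^{-1}$.

Along a subsequence, therefore, $V_N^\pm\to V^\pm$ in $C([0,T];L^2)$. We may assume that the vorticities, the forces and their curls converge weakly-$*$. Hence we can pass to the limit in \eqref{eq:weak}. The limits are Yudovich solutions with a common force $F$ and the stated bounds on the curls. They vanish at $t=0$, and they differ at $t=T$ by \eqref{eq:final}.

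\item \emph{Regularity of the force.} Equation \eqref{eq:weak} does not change if a gradient is added to $F$. Let $F_1$ be the Biot--Savart field in $\mathbb R^2$ of $1_\Omega\curl F$. It is bounded in $W^{1,r}(\Omega)$ for each $r<\infty$. The field $F-F_1$ is curl-free in $\Omega$, and it is bounded in $L^2$ uniformly in time. Up to a gradient, it is therefore a combination, with bounded coefficients, of the fields $J(x-p_l)/|x-p_l|^2$, where $p_l$ is an interior point of the $l$-th hole. These fields are smooth on $\overline\Omega$. We replace $F$ by the sum of $F_1$ and this combination.\qedhere
\end{enumerate}
\end{proof}

\section{Domains that satisfy the stretching condition}\label{sec:examples}

In both examples we take $U=\rot\Psi$, where $\Psi\in H^1_0(\Omega)$ solves $-\Delta\Psi=1$. Then $\curl U=1$. The function $\Psi$ is positive in $\Omega$, continuous on $\overline\Omega$ and constant along trajectories, so no trajectory reaches the boundary. We write $f\asymp g$ if $cg\le f\le Cg$.

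\subsection{Corners and polygons}

\begin{theorem}[Large corners]\label{thm:corner}
Suppose that a bounded Lipschitz domain $\Omega$ coincides, near one boundary point, with a sector of angle $\Theta\in(\pi/2,2\pi)\setminus\{\pi\}$. Then $\Omega$ satisfies the stretching condition, and the conclusion of Theorem~\ref{thm:main} holds.
\end{theorem}

\begin{proof}
Let the sector be $\{|\arg z|<\Theta/2\}$, and put $r=|z|$ and $\beta=\pi/\Theta\in(1/2,2)\setminus\{1\}$.

\emph{Expansion at the corner.} The function
\[
\Psi_0=-\frac{r^2}4+\begin{cases}\operatorname{Re}(z^2)/(4\cos\Theta),&\Theta\ne3\pi/2,\\ \operatorname{Re}(z^2\log z)/(3\pi),&\Theta=3\pi/2,\end{cases}
\]
solves $-\Delta\Psi_0=1$ and vanishes on both sides of the sector. By reflection in the variable $z^\beta$, the difference $\Psi-\Psi_0$ is the real part of a power series in $z^\beta$ without constant term. Since $\beta<2$, there are $\beta'>\beta$ and $a_0\in\mathbb R$ such that, near the vertex,
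\[
|D^j(\Psi-a_0\operatorname{Re}z^\beta)|\le Cr^{\beta'-j}\qquad(0\le j\le3).
\]
Hopf's lemma gives $\Psi\ge c\operatorname{Re}z^\beta$ on a small arc $r=\mathrm{const}$, and the maximum principle extends this to the enclosed sector. Hence $a_0>0$. For small $r_0$ and $r<r_0$ we conclude
\begin{equation}\label{eq:corner}
\Psi\le Cr^\beta,\qquad|U|\asymp r^{\beta-1},\qquad|D^jU|\le Cr^{\beta-1-j}\quad(j=1,2).
\end{equation}
With $g=\operatorname{Im}z^\beta$, the Cauchy--Riemann equations also give $|U\cdot\nabla g|\ge cr^{2\beta-2}$.

\emph{Condition (S1).} Let $d=d_n$ and $x\in B(z_n,d/4)$. Then $\Psi(x)\asymp d^\beta$, so $r\ge cd$ along the trajectory of $x$. By \eqref{eq:corner}, the time derivative of $r^{2-\beta}$ is bounded. The trajectory therefore stays in $\{r<r_0\}$ for $|t|\le t_0$, with $t_0$ independent of $n$. Now \eqref{eq:corner} and Lemma~\ref{lem:flow} give (S1).

\emph{Condition (S2).} Along the trajectory, $g$ is strictly monotone. As long as $r\le d^{1/2}$, we have $|g|\le d^{\beta/2}$. If $\beta<1$, then $|\dot g|\ge cd^{\beta-1}$ during this time. If $\beta>1$, then $|\dot g|\ge c|g|^{2-2/\beta}$, so that $\operatorname{sgn}(g)|g|^{2/\beta-1}$ changes at a rate of at least $c$. In both cases the trajectory reaches a point $x'=\Phi_A(x)$ with $|x'|=d^{1/2}$ at a time $A\le Cd^{1-\beta/2}$. Since $D\Phi_A(x)U(x)=U(x')$ and $\det D\Phi_A=1$,
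\[
\|D\Phi_A(x)\|\ge\max\Big\{\frac{|U(x')|}{|U(x)|},\frac{|U(x)|}{|U(x')|}\Big\}\ge c\,d^{-|\beta-1|/2}.
\]
Thus (S2) holds for any positive $\gamma<\min\{1-\beta/2,\,|\beta-1|/2\}$.
\end{proof}

By a polygon we mean a bounded Lipschitz domain, possibly with holes, whose boundary consists of finitely many segments.

\begin{corollary}[Classification of polygons]\label{cor:polygons}
For a polygon $\Omega$, the following are equivalent.
\begin{enumerate}[i.)]
\item For every force with bounded curl, Yudovich solutions are determined by their initial velocity.
\item $\Omega$ is a rectangle or a triangle without an obtuse angle.
\end{enumerate}
\end{corollary}

\begin{proof}
If i.) holds, then all interior angles are at most $\pi/2$ by Theorem~\ref{thm:corner}. So there are no holes, and the exterior angles are at least $\pi/2$ and add up to $2\pi$. This is ii.).

The converse is known. On simply connected polygons with angles at most $\pi/2$, Di~Plinio and Temam \cite{DT} prove $\|\nabla V\|_r\le Cr\|\curl V\|_r$ for $V\in J_{L^2}$ and $2\le r<\infty$. For two solutions with the same force, $E=\|V_1-V_2\|_2^2$ then satisfies $E'\le CrE^{1-1/r}$. If $E(0)=0$, this gives $E\le(Ct)^r$, and Yudovich's argument concludes by letting $r\to\infty$.
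\end{proof}

\subsection{Domains without corners}
In the next example the speed of $U$ is bounded above and below near the boundary. The stretching comes from shear instead.

\begin{theorem}[$C^{1,\alpha}$ domains]\label{thm:holder}
For every $\alpha\in(0,1/2)$ there is a bounded, simply connected $C^{1,\alpha}$ domain that satisfies the stretching condition. The conclusion of Theorem~\ref{thm:main} holds on this domain.
\end{theorem}

\begin{proof}
Let $g(z)=\sum_{j\ge0}\gamma_jz^{k_j}$ with $k_0=0$, $\gamma_0=1$, and $k_j=2^j$, $\gamma_j=c\,2^{-\alpha j}$ for $j\ge1$. We choose $c>0$ so that $\sum_{j\ge1}\gamma_j\le1/2$. This Weierstrass series is $C^\alpha$ on the closed unit disc $\overline{\mathbb D}$, and $|g-1|\le1/2$. A primitive $f$ of $g$ is therefore bi-Lipschitz on $\overline{\mathbb D}$, and $\Omega=f(\mathbb D)$ is a $C^{1,\alpha}$ domain. We place the sector of Definition~\ref{def:S} along the inner normal at any boundary point.

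\emph{Coordinates.} We have $-\Delta(\Psi\circ f)=|g|^2$. By Schauder's estimates $\Psi\circ f\in C^{2,\alpha}(\overline{\mathbb D})$, and by Hopf's lemma its normal derivative does not vanish. Hence $|U|\asymp1$ and $\Psi\asymp\dist(\cdot,\partial\Omega)$ near $\partial\Omega$. The components of $U$ are harmonic functions, so $|D^jU|\le C\Psi^{-j}$ there. A point of $B(z_n,d_n/4)$ has $\Psi\asymp d_n$. Thus Lemma~\ref{lem:flow} gives (S1).

Write $z=e^{i\xi-y}$. For small $\lambda\ge0$, the level set $\{\Psi\circ f=\lambda\}$ is a graph $y=Y(\xi,\lambda)$, where $Y\in C^2$, $Y(\xi,0)=0$ and $Y_\lambda\asymp1$. In particular, $Y\asymp\lambda$ and $|Y_\xi|\le CY$. The coordinates $(\xi,\lambda)$ are bi-Lipschitz near $\partial\Omega$. In them the area element is $\varrho\,d\xi\,d\lambda$, with
\[
\varrho=e^{-2Y}|g|^2Y_\lambda\asymp1 .
\]
The flow of $U$ is $\dot\lambda=0$, $\dot\xi=\pm1/\varrho$, with a fixed sign.

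\emph{Condition (S2).} Let $d=d_n$, $\lambda\asymp d$ and $A=d^{1/2-\alpha}$. In time $A$, the variable $\xi$ sweeps an interval $I$ of length $|I|\asymp A$, which is determined by $\int_I\varrho\,d\xi=A$. We differentiate this identity in $\lambda$, keeping the initial value of $\xi$ fixed. This gives
\begin{equation}\label{eq:shear}
\|D\Phi_A\|\ge c\,\Big|\frac{\partial\xi(A)}{\partial\lambda}\Big|\ge c\,\Big|\int_I\partial_\lambda\varrho\,d\xi\Big| .
\end{equation}
With $\phi=e^{-2Y}Y_\lambda^2\asymp1$ we have
\[
-\partial_\lambda\varrho=\phi\sum_{j,l}\gamma_j\gamma_l(k_j+k_l)\,e^{-(k_j+k_l)Y}e^{i(k_j-k_l)\xi}+O(1).
\]
The functions $\phi e^{-kY}$ are bounded in $C^1$ with respect to $\xi$, uniformly in $k\ge0$, because $|Y_\xi|\le CY$. For $j\ne l$ we have $k_j+k_l\le3|k_j-k_l|$. One integration by parts therefore bounds the integral over $I$ of the $(j,l)$ term by $C\gamma_j\gamma_l$, and these bounds are summable.

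The diagonal terms are nonnegative, and a term with $k_j\asymp1/d$ is at least $cd^{2\alpha-1}$. So \eqref{eq:shear} yields
\[
\|D\Phi_A\|\ge cAd^{2\alpha-1}-C\ge c\,d^{-(1/2-\alpha)}.
\]
Thus (S2) holds for any positive $\gamma<1/2-\alpha$.
\end{proof}

\begin{remark}
The threshold $\alpha=1/2$ is the one above which Agrawal and Nahmod \cite{AN2} prove uniqueness. Their theorem is stated without force, so the exponents match although the two settings are not identical.
\end{remark}

\appendix
\section{Proof of an auxiliary result}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
Along the trajectory we use the frame $E_1=U$, $E_2=JU/|U|^2$. Its matrix has determinant $1$ and norm at most $R$. The flow preserves $U$ and area, so
\[
D\Phi_tE_1=E_1,\qquad D\Phi_tE_2=E_2+\mathfrak s(t)E_1,
\]
where the right-hand sides are evaluated at $\Phi_t(x)$ and $\mathfrak s(0)=0$. Differentiating in time gives
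\[
\dot{\mathfrak s}\,E_1=E_2\cdot\nabla U-U\cdot\nabla E_2,\qquad\text{hence}\qquad|\dot{\mathfrak s}|\le\frac{2|\nabla U|}{|U|^2}\le2R^3 .
\]
It follows that $\|D\Phi_t\|=\|(D\Phi_t)^{-1}\|\le CR^5$. By variation of constants,
\[
D^2\Phi_t=\int_0^tD\Phi_t\,(D\Phi_s)^{-1}\,\nabla^2U(\Phi_s)\,[D\Phi_s,D\Phi_s]\,ds ,
\]
and therefore $\|D^2\Phi_t\|\le CR^{21}$.
\end{proof}

\end{document}
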